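\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\WO{\mathring{W}^{1}_{2}}
\newcommand\capa{\operatorname{cap}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title{A Wiener criterion for SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wiener criterion, capacity, maximum principle,
stochastic partial differential equations, exceptional times}
\subjclass[2020]{60H15, 35R60, 31B15}

\begin{abstract}
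We ask at which boundary points the solutions of all uniformly
parabolic SPDEs with gradient noise take zero Dirichlet data
continuously, almost surely and at all times. In the plane, for
bounded measurable coefficients, the answer is Wiener's classical
condition. In higher dimensions that condition is insufficient, even
for constant coefficients and arbitrarily weak noise. For noise with
bounded divergence we replace it with a new series test, which is
sufficient in every bounded open set and necessary under an interior
twisted cone condition.
\end{abstract}

\maketitle

Wiener's criterion \cite{Wi} describes the boundary points at which
harmonic functions take their Dirichlet data continuously. By
\cite{LSW} the answer is the same for all symmetric uniformly elliptic
operators in divergence form, and by \cite{Ma} the partial sums of
Wiener's series give a modulus of continuity. This paper provides
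counterparts of these results for SPDEs whose stochastic term contains
the gradient of the solution.

For such equations even smooth boundaries are troublesome. The noise
makes the boundary move like a Brownian path, and one has to control
all the exceptional times of that path at once. Krylov \cite{Kr03a}
found that on the half line the H\"older exponent at the boundary can
be arbitrarily small. He proved H\"older continuity there for
coefficients independent of $x$, by means of a square root law
\cite{Kr03b} and a maximum principle \cite{Kr07}. Gerencs\'er \cite{Ge}
extended this to $C^{1}$ domains, for sufficiently smooth coefficients
and finitely many gradient noises. For noise tangent to the boundary
there is a Schauder theory \cite{Du}. Weighted Sobolev estimates are
available in nonsmooth domains \cite{Ki}, but they do not give
continuity at the boundary. For interior results with measurable
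coefficients see \cite{DG} and \cite{ASV}. We know of no earlier
capacitary test for SPDEs with gradient noise.

It turns out that Wiener's test survives in the plane and has to be
changed in higher dimensions. If the scaled capacities are grouped into
blocks of lengths $1,2,4,\dots$, the classical test involves their
arithmetic means over the blocks. The stochastic test involves instead
the logarithmic means defined in \eqref{Gamma}. They come from a moment
estimate: passing a scale with capacity $\gamma$ reduces the $p$th
power of the solution by a factor of order $(1+p\gamma)^{-\varepsilon}$,
uniformly in $p$.

The results are stated in Section \ref{s1}, and Section \ref{s2}
collects the tools. The moment estimate is obtained in Section
\ref{s3}. In Section \ref{s4} it takes over the role that the counting
of good dyadic scales plays in \cite{Kr03b}, \cite{Kr07}, and \cite{Ge},
and yields sufficiency. Necessity is proved in Section \ref{s5} by
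constructing exceptional times.

Throughout, $d\geq2$, $D_{i}=\partial/\partial x^{i}$, and repeated
indices of coefficients are summed. We write $B_{r}(x)$ for open balls,
$B_{r}=B_{r}(0)$, $|G|$ for the volume of $G$, and $\|\cdot\|_{p}$ for
the norm in $L_{p}(\bR^{d})$. The closure of $C_{0}^{\infty}(G)$ in
$W^{1}_{2}(G)$ is $\WO(G)$, and its elements are extended by zero.
Inequalities and suprema in $x$ are understood up to null sets. Large
constants are called $N$ and small positive ones $c$; their values may
differ between occurrences.

\section{The criterion}\label{s1}

Let $D\subset\bR^{d}$ be a bounded open set. Let $w^{1},w^{2},\dots$ be
independent Wiener processes relative to a complete right-continuous
filtration $(\cF_{t})$ on $(\Omega,\cF,P)$. We consider the equation
\begin{equation}\label{eq}
du_{t}=\big(D_{i}(a^{ij}_{t}D_{j}u_{t}+f^{i}_{t})+f_{t}\big)\,dt
+(\sigma^{ik}_{t}D_{i}u_{t}+g^{k}_{t})\,dw^{k}_{t}
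\end{equation}
in $D$ with zero boundary condition. The coefficients and free terms
are defined for $x\in\bR^{d}$ and are measurable for the product of the
predictable and Borel $\sigma$-fields. The \emph{data} are an
$\cF_{0}$-measurable $u_{0}$ and the free terms. We always assume that
$u_{0}$, $f$, $f^{i}$, and $|g|_{\ell_{2}}$ are bounded by a constant.

\begin{assumption}\label{a1}
For a constant $\delta\in(0,1]$, all $\lambda\in\bR^{d}$, and all
$(\omega,t,x)$,
$$
|a\lambda|\leq\delta^{-1}|\lambda|,\qquad
\bar a^{ij}\lambda^{i}\lambda^{j}\geq\delta|\lambda|^{2},
\quad\text{where}\quad
\bar a^{ij}:=a^{ij}-\tfrac12\sigma^{ik}\sigma^{jk}.
$$
\end{assumption}

\begin{assumption}\label{a2}
If $d\geq3$, the generalized divergences $D_{i}\sigma^{ik}$ are
functions and $|D_{i}\sigma^{i\cdot}|_{\ell_{2}}\leq K$ for a constant
$K$. If $d=2$, nothing is required.
\end{assumption}

Assumption \ref{a2} covers Lipschitz $\sigma$ as well as bounded
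divergence-free $\sigma$ with no continuity. By \cite{KR} there is a
unique solution, which is continuous in $L_{2}(D)$ and locally square
integrable in time with values in $\WO(D)$. We say that a sample of $u$
\emph{vanishes at} $(t,x_{0})\in(0,\infty)\times\partial D$ if
$$
\lim_{r\downarrow0}\ \sup_{|s-t|<r}\ \sup_{B_{r}(x_{0})}|u_{s}|=0 .
$$
We call $x_{0}$ \emph{regular} for \eqref{eq} if, for any data, almost
surely $u$ vanishes at $(t,x_{0})$ for all $t>0$.

For compact $F$ let $\capa F$ be the infimum of
$\|\phi\|_{2}^{2}+\|\nabla\phi\|_{2}^{2}$ over
$\phi\in C_{0}^{\infty}(\bR^{d})$ with $\phi\geq1$ near $F$. Put
$$
\gamma_{k}=\gamma_{k}(x_{0})
=\capa\{x\in\bar B_{1}:x_{0}+2^{-k}x\notin D\}.
$$
The point $x_{0}$ is regular for the Laplacian if and only if
\begin{equation}\label{W}
\sum_{k}\gamma_{k}=\infty .
\end{equation}
For $m=0,1,\dots$ and $A>1$ let $I_{m}=\{k:2^{m}\leq k<2^{m+1}\}$ and
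\begin{equation}\label{Gamma}
\Gamma_{m}(x_{0},A)=\inf\Big\{\lambda>0:\
2^{-m}\sum_{k\in I_{m}}\ln\Big(1+\frac{\gamma_{k}}{\lambda}\Big)
\leq\ln A\Big\}.
\end{equation}
Since the logarithm is increasing and concave,
\begin{equation}\label{means}
\min_{k\in I_{m}}\gamma_{k}\leq(A-1)\Gamma_{m}(x_{0},A)
\leq2^{-m}\sum_{k\in I_{m}}\gamma_{k}.
\end{equation}

We say that $x_{0}$ satisfies the \emph{twisted cone condition} with
constant $\theta\in(0,1)$ if there is a $1$-Lipschitz curve
$\varphi:[0,r_{0}]\to\bR^{d}$ with $\varphi(0)=x_{0}$ and
$B_{\theta r}(\varphi(r))\subset D$ for $0<r\leq r_{0}$. This holds at
the vertex of an interior cone and at all boundary points of John
domains. The model problem is
\begin{equation}\label{model}
du_{t}=\big(\tfrac12(1+\beta^{2})\Delta u_{t}+1\big)\,dt
+\beta D_{i}u_{t}\,dw^{i}_{t},\qquad u_{0}=0,
\end{equation}
with zero boundary condition and a constant $\beta>0$. Our main result
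is the following.

\begin{theorem}\label{t1}
Let $x_{0}\in\partial D$. If $d\geq3$, suppose that $x_{0}$ satisfies
the twisted cone condition. Then the following are equivalent:

(i) $x_{0}$ is regular for every equation \eqref{eq} satisfying
Assumptions \ref{a1} and \ref{a2};

(ii) $x_{0}$ is regular for the coefficients of \eqref{model}, for
every $\beta>0$;

(iii) we have
\begin{equation}\label{SW}
\sum_{m}2^{m}\,\Gamma_{m}(x_{0},A)=\infty\qquad\text{for every }A>1 .
\end{equation}

If $d=2$, these properties are also equivalent to \eqref{W}.
\end{theorem}

Both directions have quantitative forms. The first one needs no
assumption on $D$.

\begin{theorem}\label{t2}
Under Assumptions \ref{a1} and \ref{a2} there is an $A=A(d,\delta)>1$
with the following property. For any data and $0<T_{0}<T$ there is a
finite random variable $\xi$ such that almost surely, for all
$x_{0}\in\partial D$, $t\in[T_{0},T]$, and $m\geq1$,
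$$
\sup_{|x-x_{0}|<2^{-2^{m}}}|u_{t}(x)|
\leq\xi\exp\Big(-\sum_{j<m}2^{j}\,\Gamma_{j}(x_{0},A)\Big).
$$
\end{theorem}

\begin{theorem}\label{t3}
Let $x_{0}$ satisfy the twisted cone condition with constant $\theta$.
There is a $c_{0}=c_{0}(d,\theta)>0$ such that, if the series in
\eqref{SW} converges for $A=\exp(c_{0}\beta^{2})$, then almost surely
the solution of \eqref{model} fails to vanish at $(t,x_{0})$ for a
dense set of $t>0$.
\end{theorem}

We recall some classical facts (see, for instance, \cite{FOT}). A
compact set $F$ carries an equilibrium measure $\nu$. Its mass and its
energy $(\nu,(1-\Delta)^{-1}\nu)$ both equal $\capa F$, and $\capa F$
is the largest ratio of squared mass to energy among measures on $F$.
The potential $(1-\Delta)^{-1}\nu$ at $x$ equals $Ee^{-\tau}$, where
$\tau$ is the hitting time of $F$ by the diffusion with generator
$\Delta$ started at $x$.

\begin{proof}[Proof of Theorem \ref{t1}]
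Theorem \ref{t2} shows that (iii) implies (i), and (i) contains (ii).
Under the twisted cone condition (ii) implies (iii) by Theorem
\ref{t3}.

In any dimension (ii) implies \eqref{W}. Indeed, for \eqref{model} we
have $0\leq u_{1}\leq1$ and $Eu_{1}(x)=E(1\wedge\tau_{x})$, where
$\tau_{x}$ is the exit time from $D$ of a Brownian motion started at
$x$. By dominated convergence $\tau_{x}\to0$ in probability as
$x\to x_{0}$, and this is regularity for the Laplacian.

It remains to derive (iii) from \eqref{W} when $d=2$. On $\bar B_{2}$
the kernel of $(1-\Delta)^{-1}$ is then comparable to $\ln(4/|x|)$.
Contracting the equilibrium measure associated with $\gamma_{k}$ by the
factor $2^{-j}$ therefore gives a measure of mass $\gamma_{k}$ and
energy at most $N(\gamma_{k}+j\gamma_{k}^{2})$. Hence
$\gamma_{k-j}\geq c\gamma_{k}/(1+j\gamma_{k})$, so that
$$
2^{m}\min_{k\in I_{m}}\gamma_{k}
\geq c\min\Big(1,\sum_{k\in I_{m+1}}\gamma_{k}\Big).
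$$
Now use \eqref{means}.
\end{proof}

\begin{corollary}\label{c1}
For each $d\geq3$ there is a bounded domain with the following
properties. All its boundary points are regular for the Laplacian. Yet,
for every $\beta>0$, almost surely the solution of \eqref{model} fails
to vanish at a fixed boundary point for a dense set of times.
\end{corollary}

\begin{proof}
Take a unit vector $e$ and an infinite set $S$ of positive integers.
Remove from $B_{1}$ the origin and the closed balls with centers
$3\cdot2^{-k-2}e$ and radii $2^{-k-3}$, $k\in S$. The resulting domain
$D_{S}$ contains a half ball centered at $0$. Also, $\gamma_{k}(0)$ is
comparable to $2^{-(d-2)(k'-k)}$, where $k'=\min(S\cap[k,\infty))$.
Thus \eqref{W} holds at $0$, and it clearly holds at the other boundary
points. Let $S$ be the set of squares. Then
$$
\sum_{k\in I_{m}}\ln(1+4^{m}\gamma_{k})\leq N2^{m/2}(m+1)^{2}.
$$
So for each $A>1$ we have $\Gamma_{m}(0,A)\leq4^{-m}$ for large $m$,
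and Theorem \ref{t3} applies.
\end{proof}

\begin{remark}
In contrast with \cite{LSW}, regularity can depend on the equation. Let
$S=\{k_{j}\}$, where $k_{1}=2$ and
$k_{j+1}=k_{j}+\lceil b\ln^{2}k_{j}\rceil$ with $b>0$. For
$\lambda=2^{-m}$ and $\lambda=4^{-m}$ and large $m$, the mean in
\eqref{Gamma} lies between $c/b$ and $N/b$. The series in \eqref{SW}
thus diverges if $\ln A<c/b$ and converges if $\ln A>N/b$. Given an
equation, the origin is regular for it in $D_{S}$ if $b$ is small. In
the same domain it is irregular for \eqref{model} if $\beta$ is large.
\end{remark}

\begin{remark}
By \eqref{means}, conditions \eqref{W} and \eqref{SW} agree when
$\gamma_{k}$ is nonincreasing, as it is for Lebesgue's spine. If
$\gamma_{k}$ is bounded away from zero, Theorem \ref{t2} gives power
decay with a nonrandom exponent, which is the type of conclusion
reached in \cite{Kr07} and \cite{Ge}.
\end{remark}

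\begin{remark}
For $d\geq3$ no test that uses only the sizes of the $\gamma_{k}$, up
to constant factors, can be exact in all open sets. Remove from $B_{1}$
the origin and the spheres $|x|=2^{-j^{2}}$. The capacities are
comparable to those in Corollary \ref{c1}. However, the solution of
\eqref{model} now vanishes at the origin: inside a small sphere it is
dominated, after a translation, by the solution in $B_{1}$ near a point
of $\partial B_{1}$. So the twisted cone condition cannot simply be
omitted. We do not know whether Assumption \ref{a2} can be; it enters
only through Lemma \ref{l-source}.
\end{remark}

\section{Auxiliary results}\label{s2}

Here only Assumption \ref{a1} is used. Let $G$ be open and let $h$ be
an $\cF_{s}$-measurable element of $L_{2}(G)$. By $\cT^{G}_{s,t}h$ we
denote the solution of the homogeneous equation \eqref{eq} in $G$ with
zero boundary condition and value $h$ at time $s$. We omit $G$ when
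$G=\bR^{d}$.

The maximum principle (\cite[Theorem 1.1]{Kr07}; see \cite{Kr13} for
arbitrary open sets) says the following. If $z$ satisfies \eqref{eq} in
$G$ with $f^{i}=g=0$, $fI_{z>0}\leq0$, $z^{+}_{t}\in\WO(G)$, and
$z_{s}\leq0$, then $z_{t}\leq0$ for $t\geq s$. In particular, for
$h\geq0$,
$$
0\leq\cT^{G}_{s,t}h\leq\cT_{s,t}h\leq\|h\|_{\infty}.
$$
If $G_{n}\uparrow G$, then $\cT^{G_{n}}_{s,t}h\uparrow\cT^{G}_{s,t}h$,
by comparison, the energy estimate, and uniqueness. For bounded $G$,
$p\geq2$, and $0\leq h\in L_{2p}(G)$ we have
\begin{equation}\label{jensen}
(\cT^{G}_{s,t}h)^{p}\leq(\cT^{G}_{s,t}1)^{p-1}\,\cT_{s,t}(h^{p}).
\end{equation}
To see this, apply $\cT^{G}_{s,t}$ to
$h^{p}\geq\lambda^{p}+p\lambda^{p-1}(h-\lambda)$ and optimize over
rational $\lambda>0$.

We freely use It\^o's formula for integral functionals of solutions
(\cite{Kr07}, \cite{Kr13}, \cite{DG}). For $z_{t}=\cT_{0,t}h$ and a
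bounded Lipschitz weight $\varrho(t,x)\geq0$, it gives, together with
Young's inequality,
\begin{equation}\label{energy}
\frac{d}{dt}E\int z_{t}^{2}\varrho\,dx\leq E\int z_{t}^{2}
\Big(\partial_{t}\varrho
+\frac{|\nabla\varrho|^{2}}{2\delta^{3}\varrho}\Big)dx .
\end{equation}
The same computation shows that, for bounded data with compact support,
$e^{|x|}z$ and $e^{|x|}\nabla z$ are square integrable on
$\Omega\times(0,T)\times\bR^{d}$. In that case we may integrate the
equation over the whole space.

Shifts and parabolic dilations preserve Assumption \ref{a1}, and
magnifying the scale $r$ to the scale $1$ replaces $K$ with $rK$. Also,
$P$ may be conditioned on any event of $\cF_{0}$. Hence the estimates
below hold conditionally on $\cF_{0}$ as well.

Fix $\kappa=\delta^{3}/64$ and put
$[h]_{\lambda}^{2}=\int h^{2}e^{-\lambda|x|^{2}}dx$. Let $\mu$ be the
probability measure with density proportional to $e^{-\kappa|x|^{2}}$.

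\begin{lemma}\label{l-sup}
There are $\varepsilon\in(0,1]$ and $N$, depending only on $d,\delta$,
with the following property. For any $\cF_{0}$-measurable
$h\in L_{2}(\bR^{d})$ there is a random variable $\xi$ such that
$E(\xi^{\varepsilon}|\cF_{0})\leq N$ and
$$
|\cT_{0,t}h(x)|\leq\xi\,[h]_{\kappa}\,e^{\kappa|x|^{2}},
\qquad t\in[3,4],\ x\in\bR^{d}.
$$
\end{lemma}

\begin{proof}
We may assume that $[h]_{\kappa}=1$. Let $z_{t}=\cT_{0,t}h$. For
$\varrho=\exp(-\kappa(1+t/8)|x|^{2})$ and $t\leq4$ the right side of
\eqref{energy} is nonpositive. Hence
$$
Y_{y}:=\int_{0}^{4}\!\!\int_{B_{2}(y)}z^{2}\,dx\,dt
\quad\text{satisfies}\quad
EY_{y}\leq4e^{(3\kappa/2)(|y|+2)^{2}}=:M_{y}.
$$
By \cite[Theorem 2.1]{DG} there are $\vartheta\in(0,1]$ and $N$,
depending only on $d,\delta$, such that for all $\alpha>0$ and
$\lambda\geq1$
$$
P\Big(\sup_{[3,4]\times B_{1}(y)}z^{2}\geq N\lambda\alpha,\
Y_{y}\leq\alpha\Big)\leq N\lambda^{-\vartheta}.
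$$
Take $\lambda=\Lambda e^{|y|}$ and $\alpha=\lambda M_{y}$, use
Chebyshev's inequality for $Y_{y}$, and sum over
$y\in d^{-1/2}\bZ^{d}$. Outside an event of probability
$N\Lambda^{-\vartheta}$ we get
$|z_{t}(x)|\leq N\Lambda e^{\kappa|x|^{2}}$ for all $x$ and
$t\in[3,4]$. Thus $\varepsilon=\vartheta/2$ works.
\end{proof}

Let $z^{s}_{t}$, $t\geq s$, be the solution of \eqref{eq} in $D$ with
$z^{s}_{s}=0$, so that $u_{t}=\cT^{D}_{s,t}u_{s}+z^{s}_{t}$.

\begin{lemma}\label{l-free}
For each $l>d+2$ there is an $N$ such that, for all $s\geq0$ and
$r\in(0,1]$,
$$
E\sup_{s\leq t\leq s+r^{2}}\|z^{s}_{t}\|_{\infty}^{l}\leq Nr^{l-d}.
$$
In particular, $u$ is almost surely bounded on each $[0,T]\times D$.
\end{lemma}

\begin{proof}
Here $N$ may depend on $D$, $l$, and the bounds on the data. Put
$p=2l/\varepsilon$. Take an interval $J=[s',s'')$ of length
$\rho^{2}\leq1$ and let $z=z^{s'}$. It\^o's formula, applied to
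truncated powers, and Young's inequality give
$$
\frac{d}{dt}E\|z_{t}\|_{2p}^{2p}
\leq NE\int_{D}(|z_{t}|^{2p-2}+|z_{t}|^{2p-1})\,dx
\leq\rho^{-2}E\|z_{t}\|_{2p}^{2p}+N\rho^{2p-2}.
$$
Hence $E\|z_{s''}\|_{2p}^{2p}\leq N\rho^{2p}$. Set
$Z_{J}=\|\cT^{D}_{s'',s''+\rho^{2}}z_{s''}\|_{\infty}$. Cover $D$ by
$N\rho^{-d}$ balls of radius $\rho/2$. By \eqref{jensen} and Lemma
\ref{l-sup} at the scale $\rho/2$,
$$
Z_{J}^{p}\leq N\rho^{-d/2}\xi\|z_{s''}\|_{2p}^{p},
\qquad E\xi^{\varepsilon}\leq N\rho^{-d}.
$$
The Cauchy--Schwarz inequality yields $EZ_{J}^{l}\leq N\rho^{l-d}$.

Fix $t\in(s,s+r^{2}]$. The maximal dyadic subintervals $J=[s',s'')$ of
$[s,s+r^{2})$ with $s''+|J|\leq t$ partition $[s,t)$. They satisfy
$t-s''<3|J|$, so at most two of them have any given length. By
linearity $z^{s}_{t}=\sum_{J}\cT^{D}_{s'',t}z^{s'}_{s''}$ in
$L_{2}(\Omega\times D)$, and by the maximum principle the term with
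index $J$ is bounded by $Z_{J}$. Using rational $t$ and continuity in
$L_{2}$, we obtain
$$
\sup_{t}\|z^{s}_{t}\|_{\infty}
\leq2\sum_{j\geq1}\max_{|J|=2^{-j}r^{2}}Z_{J},
$$
where $J$ runs through all dyadic subintervals. The norm of the right
side in $L_{l}(\Omega)$ is at most
$N\sum_{j}2^{j/l}(2^{-j/2}r)^{1-d/l}\leq Nr^{1-d/l}$.
\end{proof}

The next lemma is a stochastic form of Borell's reverse
hypercontractivity \cite{Bo}. It is proved by Gross's method \cite{Gr}
of moving the exponent.

\begin{lemma}\label{l-rev}
There are $q\in(0,1/2]$ and $N$, depending only on $d,\delta$, such
that for $T\in[1,3]$ and $\cF_{0}$-measurable $h\in L_{2}(\bR^{d})$
with $0\leq h\leq1$
$$
E\Big(\int(\cT_{0,T}h)^{-q}\,d\mu\,\Big|\,\cF_{0}\Big)
\leq N\Big(\int h^{q}\,d\mu\Big)^{-1}.
$$
\end{lemma}

\begin{proof}
Take $\eta>0$ and put $\phi_{t}=\ln(\eta+\cT_{0,t}h)$,
$p=p(t)=q(1-2t/T)$, and
$$
H_{t}=\frac1p\ln\int e^{p\phi_{t}}d\mu,\qquad
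d\pi_{t}=e^{p(\phi_{t}-H_{t})}d\mu,\qquad
I_{t}=\int|\nabla\phi_{t}|^{2}\,d\pi_{t}.
$$
The value $p=0$ is harmless, because $H$ is a smooth function of $p$
and $\int p^{-1}(e^{p\phi}-1)\,d\mu$. By It\^o's formula
$dH=\Phi\,dt+\Psi^{k}dw^{k}$, where
$\Psi^{k}=\int\sigma^{ik}D_{i}\phi\,d\pi$ and
$$
\Phi=(1-p)\int\bar a^{ij}D_{i}\phi D_{j}\phi\,d\pi-\frac p2|\Psi|^{2}
+2\kappa\int x^{i}a^{ij}D_{j}\phi\,d\pi
+\frac{p'}{p^{2}}\int\ln\frac{d\pi}{d\mu}\,d\pi .
$$
We have $|\Psi|^{2}\leq2I/\delta$. By the Gaussian logarithmic Sobolev
inequality the last integral lies between $0$ and $p^{2}I/(4\kappa)$.
Integration by parts gives
$$
2\kappa\int|x|^{2}d\pi=d+p\int x^{i}D_{i}\phi\,d\pi
\leq d+\kappa\int|x|^{2}d\pi+\frac{p^{2}I}{4\kappa},
$$
whence
$2\kappa(\int|x|^{2}d\pi)^{1/2}\leq2(\kappa d)^{1/2}+qI^{1/2}$.
Altogether, if $q$ is small,
$$
\Phi-\tfrac q2|\Psi|^{2}\geq(\delta-Nq)I-NI^{1/2}\geq-N .
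$$
Hence $\exp(-qH_{t}-Nt)$ is a nonnegative supermartingale. Since
$$
e^{-qH_{0}}=\Big(\int(\eta+h)^{q}d\mu\Big)^{-1},\qquad
e^{-qH_{T}}=\int(\eta+\cT_{0,T}h)^{-q}d\mu,
$$
the assertion follows as $\eta\downarrow0$.
\end{proof}

\section{Estimates on a single scale}\label{s3}

In this section Assumptions \ref{a1} and \ref{a2} hold with $K\leq1$,
and all constants depend only on $d,\delta$. Fix a radial nonnegative
$\zeta\in C_{0}^{\infty}(B_{1})$ with integral one and let
$\zeta_{\eta}(x)=\eta^{-d}\zeta(x/\eta)$.

\begin{lemma}\label{l-source}
Let $\nu$ be a nonrandom measure on $\bar B_{3/2}$ with finite mass
$\gamma$, and let $V=\nu*\zeta_{\eta}$ with $\eta<1/2$. Let $\tilde v$
solve \eqref{eq} in $\bR^{d}$ with $\tilde v_{0}=0$, $f=VI_{t<1}$, and
$f^{i}=g=0$. Then
$$
E\int\tilde v_{2}^{2}\,e^{|x|}\,dx\leq N\gamma^{2}.
$$
\end{lemma}

\begin{proof}
By linearity, Minkowski's inequality, and translation we may assume
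that $V=\zeta_{\eta}$.

\emph{The case $d\geq3$.} As
$\tilde v_{2}=\int_{0}^{1}\cT_{s,2}V\,ds$, it suffices to show that
$z_{t}=\cT_{0,t}V$ satisfies $E\int z_{t}^{2}e^{|x|}dx\leq N$ for
$t\in[1,2]$. Let $\cE_{t}=\|z_{t}\|_{1}$ and
$Y_{t}=\|z_{t}\|_{2}^{2}$. Then
$$
d\cE=-\Big(\int zD_{i}\sigma^{ik}dx\Big)dw^{k},\qquad
dY\leq-2\delta\|\nabla z\|_{2}^{2}\,dt
-\Big(\int z^{2}D_{i}\sigma^{ik}dx\Big)dw^{k}.
$$
Thus $Y=\bar\cE\bar Y$, where $\bar Y$ is absolutely continuous and
both $\cE$ and $\bar\cE$ are exponential martingales whose integrands
have $\ell_{2}$-norm at most one. By Nash's inequality \cite{Na},
$$
d\bar Y/dt\leq-c\,\bar Y^{1+2/d}(\bar\cE/\cE^{2})^{2/d}.
$$
Hence
$Y_{t}\leq Nt^{-d/2}\bar\cE_{t}\sup_{s\leq t}\cE_{s}^{2}/\bar\cE_{s}$,
and $EY_{t}\leq Nt^{-d/2}$ for $t\leq2$.

We pass to a weighted bound in the spirit of \cite{Gri}. Take
$\alpha>0$ and let
$$
\rho=\dist(x,B_{1})\wedge\alpha^{-1},\qquad
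\varrho=(t+\alpha)^{d}\exp\frac{\delta^{3}\rho^{2}}{4(t+\alpha)} .
$$
The expression in parentheses in \eqref{energy} is at most
$$
\frac{\varrho}{t+\alpha}
\Big(d-\frac{\delta^{3}\rho^{2}}{8(t+\alpha)}\Big)
\leq de^{2d}(t+\alpha)^{d-1}.
$$
Integrating and letting $\alpha\downarrow0$, for $t\in[1,2]$ we get
$$
E\int z_{t}^{2}e^{|x|}dx\leq N\int_{0}^{2}s^{d-1}EY_{s}\,ds\leq N .
$$

\emph{The case $d=2$.} We use a perturbation argument of Meyers' type
\cite{Me}, with power weights treated as in \cite{St}. Let $\|\cdot\|$
be the norm in $L_{2}(\Omega\times(0,2)\times\bR^{2})$. Define
$\cR(F,g)=\nabla y$, where
$$
dy=(\Delta y+D_{i}F^{i})\,dt+g^{k}dw^{k},\qquad y_{0}=0 .
$$
The operator $\cR$ is bounded in this norm. It is a convolution in $x$
whose kernel takes values in operators on the predictable part of
$L_{2}(\Omega\times(0,2))$. If $k_{t}$ is the heat kernel, the norm of
the kernel of $\cR$ at $x$ is at most
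$$
N\int_{0}^{\infty}|\nabla^{2}k_{t}(x)|\,dt
+N\Big(\int_{0}^{\infty}|\nabla k_{t}(x)|^{2}dt\Big)^{1/2}
=N|x|^{-2}.
$$
Therefore, for $\alpha\in(0,1/2)$, the kernel of
$|x|^{\alpha}\cR|x|^{-\alpha}-\cR$ is dominated by
$N|x-x'|^{-2}\big|\,|x|^{\alpha}|x'|^{-\alpha}-1\big|$. By Schur's test
with the function $|x|^{-1}$, the norm of this operator is at most
$$
\vartheta(\alpha):=N\int|e-x|^{-2}\,\big|\,|x|^{-\alpha}-1\big|\,
|x|^{-1}dx,\qquad|e|=1,
$$
and $\vartheta(\alpha)\to0$ as $\alpha\downarrow0$. (To justify the use
of kernels, first replace $k_{t}$ with $k_{t}I_{t>s}$ and then let
$s\downarrow0$.)

Write $(\zeta_{\eta}-\zeta)I_{t<1}=D_{i}F^{i}$, where $F$ is a bounded
radial field supported in $B_{1}$ with $|F|\leq1/|x|$. Let $z$ solve
\eqref{eq} in $\bR^{2}$ with $f^{i}=F^{i}$ and the other data zero.
Then $\nabla z=\cR((a-I)\nabla z+F,\sigma^{i}D_{i}z)$. The function
$\Psi=|x|^{\alpha}\nabla z$ has finite norm, and
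$\Psi=\nabla y+\Psi_{0}$, where
$$
\nabla y=\cR\big((a-I)\Psi+|x|^{\alpha}F,\ \sigma^{i}\Psi^{i}\big),
\qquad
\|\Psi_{0}\|\leq N\vartheta(\alpha)\big(\|\Psi\|+\||x|^{\alpha}F\|\big).
$$
Substituting $\Psi=\nabla y+\Psi_{0}$, we see that $y$ solves
\eqref{eq} with free terms $(f^{i})=(a-I)\Psi_{0}+|x|^{\alpha}F$ and
$g=\sigma^{i}\Psi_{0}^{i}$. By the energy estimate,
$\|\nabla y\|\leq N\|\Psi_{0}\|+N\||x|^{\alpha}F\|$. For a sufficiently
small $\alpha=\alpha(\delta)$ it follows that
$\|\Psi\|\leq N\||x|^{\alpha}F\|\leq N$.

Consequently $E\int_{0}^{2}\|\nabla z_{t}\|^{2}_{L_{1}(B_{2})}dt\leq N$,
and the equation gives $E(z_{t},\zeta)^{2}\leq N$ for $t\leq2$. In the
plane,
$$
\|z\|_{L_{2}(B_{2})}\leq N\|\nabla z\|_{L_{1}(B_{2})}+N|(z,\zeta)| .
$$
The difference $\tilde v-z$ has the free term $\zeta I_{t<1}$ and is
controlled by the energy estimate. Thus
$E\int_{0}^{2}\int_{B_{2}}\tilde v^{2}\,dx\,dt\leq N$.

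Finally, take a smooth $\chi(t,x)$ which is zero on $[0,1]\times B_{1}$
and equals one if $t\geq2$ or $|x|\geq2$. For
$\varrho=\chi^{2}e^{|x|\wedge n}$ inequality \eqref{energy} applies to
$\tilde v$, since $\varrho f=0$. The expression in parentheses is at
most $N\varrho+NI_{B_{2}}$. Apply Gronwall's lemma and let
$n\to\infty$.
\end{proof}

For the rest of the section $G$ is a bounded open set and
$$
\gamma=\capa(\bar B_{3/2}\setminus G),\qquad U_{t}=\cT^{G}_{0,t}1 .
$$

\begin{lemma}\label{l-pos}
There are $c>0$ and $R$ such that, with probability at least $c$,
$$
|\{x\in B_{R}:1-U_{2}(x)\geq c\gamma\}|\geq c .
$$
\end{lemma}

\begin{proof}
We may assume that $\gamma>0$. Let $\nu$ be the equilibrium measure of
$\bar B_{3/2}\setminus G$ and let $V=\nu*\zeta_{\eta}$. The function
$\psi=(1-\Delta)^{-1}V$ is smooth and $0<\psi\leq1$. Hence, for
$\phi\in C_{0}^{\infty}$ and then for $\phi\in W^{1}_{2}(\bR^{d})$,
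\begin{equation}\label{hardy}
\int V\phi^{2}dx\leq\int\frac{\psi-\Delta\psi}{\psi}\,\phi^{2}dx
\leq\|\phi\|_{2}^{2}+\|\nabla\phi\|_{2}^{2}.
\end{equation}
Let $v$ solve \eqref{eq} in $\bR^{d}$ with $f=V(1-v)I_{t<1}$ and the
other data zero. By the maximum principle $0\leq v\leq1\wedge\tilde v$,
with $\tilde v$ from Lemma \ref{l-source}. Since $V=0$ in
$G_{\eta}=\{x\in G:\dist(x,\partial G)>\eta\}$, the same principle
gives $\cT^{G_{\eta}}_{0,t}1\leq1-v_{t}$.

For $M(t)=E\int(2v_{t}-v_{t}^{2})\,dx$, It\^o's formula yields
$$
M'=2I_{t<1}E\int V(1-v)^{2}dx+2E\int\bar a^{ij}D_{i}vD_{j}v\,dx\geq0 .
$$
By \eqref{hardy},
$$
\gamma=\int V\,dx
\leq2\int V(1-v)^{2}dx+2\|\nabla v\|_{2}^{2}+2\|v\|_{2}^{2}.
$$
Therefore $M'\geq\delta\gamma-2M$ on $(0,1)$, and
$E\int v_{2}\,dx\geq M(2)/2\geq\delta\gamma/6$. On the other hand,
$E\int v_{2}^{2}e^{|x|}dx\leq N\gamma^{2}$ by Lemma \ref{l-source}. So
$E\int_{B_{R}}v_{2}\,dx\geq\delta\gamma/12$ for a suitable $R$. By the
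Paley--Zygmund inequality on $\Omega\times B_{R}$, the set
$$
\{(\omega,x)\in\Omega\times B_{R}:1-\cT^{G_{\eta}}_{0,2}1\geq c\gamma\}
$$
has measure at least $c$. As $\eta\downarrow0$ these sets decrease to
the corresponding set for $U_{2}$. The assertion follows with a smaller
$c$.
\end{proof}

\begin{lemma}\label{l-mom}
For all $p\geq1$ we have $E\int U_{3}^{p}\,d\mu\leq N(1+p\gamma)^{-q/2}$.
\end{lemma}

\begin{proof}
We may assume that $p\gamma\geq1$. Take an integer $l\geq1$ and put
$\rho=l^{-1/2}$ and $s_{j}=2j/l$. By subadditivity there is a
$y\in\bar B_{3/2}$ with
$\capa(\bar B_{\rho}(y)\setminus G)\geq c\rho^{d}\gamma$. Magnifying a
set does not reduce its capacity. We apply Lemma \ref{l-pos} at the
scale $\rho$ around $y$ to $\cT^{G}_{s_{j-1},t}1$, which dominates
$U_{t}$. It shows that the events
$$
\Omega_{j}=\big\{|\{x\in B_{R+2}:1-U_{s_{j}}\geq c\rho^{d}\gamma\}|
\geq c\rho^{d}\big\},\qquad j=1,\dots,l,
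$$
satisfy $P(\Omega_{j}|\cF_{s_{j-1}})\geq c$. The probability that none
of them occurs is thus at most $e^{-cl}$.

Let $h_{j}=(1-U_{s_{j}})I_{B_{R+2}}$. On $\Omega_{j}$ we have
$\int h_{j}^{q}\,d\mu\geq cl^{-d}\gamma^{q}$. By the maximum principle
$U_{3}\leq1-\cT_{s_{j},3}h_{j}$, and hence
$U_{3}^{p}\leq(p\,\cT_{s_{j},3}h_{j})^{-q}$. Now Lemma \ref{l-rev}
gives
$$
E\int U_{3}^{p}\,d\mu\leq e^{-cl}+Nl^{d+1}(p\gamma)^{-q}.
$$
Choose $l=\lceil(p\gamma)^{q/(2d+2)}\rceil$.
\end{proof}

\begin{lemma}\label{l-step}
Let $p\geq2$ and let $h\geq0$ be an $\cF_{0}$-measurable element of
$L_{2p}(G)$. Then the ratio
$\Theta=[(\cT^{G}_{0,3}h)^{p}]_{4\kappa}/[h^{p}]_{\kappa}$, with
$0/0=0$, satisfies
$$
E(\Theta^{\varepsilon/2}|\cF_{0})\leq N(1+p\gamma)^{-\varepsilon q/8}.
$$
\end{lemma}

\begin{proof}
By \eqref{jensen} and Lemma \ref{l-sup},
$(\cT^{G}_{0,3}h)^{p}\leq U_{3}^{p-1}\xi[h^{p}]_{\kappa}e^{\kappa|x|^{2}}$.
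As $2(p-1)\geq p$, we get $\Theta\leq N\xi(\int U_{3}^{p}d\mu)^{1/2}$.
The Cauchy--Schwarz and Jensen inequalities and Lemma \ref{l-mom}
finish the argument.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

Below $m$ is large and
$$
n=2^{m},\qquad n'=2n-3(m+1),\qquad R_{m}=n^{3}2^{-n},\qquad
r=2^{-n'}=R_{m+1}.
$$
In particular $2^{-n}K\leq1$, so that Section \ref{s3} applies at all
scales $2^{-k}$ with $k\geq n$. Put $T_{m}=T_{0}-8\cdot4^{-n}$ for such
$m$, and
$$
S_{m}(x_{0})=\sup_{t\in[T_{m},T]}\ \sup_{B_{R_{m}/2}(x_{0})}|u_{t}|.
$$

\emph{Step 1: one block of scales.} Consider the triples $(\tau,y,p)$
such that $\tau\in r^{2}\bZ\cap[T_{m+1},T+r^{2}]$, the point
$y\in rd^{-1/2}\bZ^{d}$ is within distance one of $D$, and
$p\in\{2,\dots,n^{2}\}$. For large $m$ there are at most $2^{(2d+5)n}$
of them. Fix one and set
$$
t_{k}=\tau-4^{1-k},\qquad \bar u_{t}=\cT^{D}_{t_{n},t}|u_{t_{n}}|,\qquad
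\hat\gamma_{k}=\capa\{x\in\bar B_{3/2}:y+2^{-k}x\notin D\},
$$
$$
J_{k}^{2}=2^{kd}\int\bar u_{t_{k}}^{2p}
\exp(-\kappa4^{k}|x-y|^{2})\,dx .
$$
Note that $t_{k+1}-t_{k}=3\cdot4^{-k}$. By Lemma \ref{l-step} at the
scale $2^{-k}$ we have $J_{k+1}=2^{d/2}\Theta_{k}J_{k}$, where
$\Theta_{k}$ is $\cF_{t_{k+1}}$-measurable and
$$
E(\Theta_{k}^{\varepsilon/2}|\cF_{t_{k}})
\leq N(1+p\hat\gamma_{k})^{-\varepsilon q/8}.
$$
We use this for $n\leq k<n'$. From the time $t_{n'}=\tau-4r^{2}$ on, we
use \eqref{jensen} and Lemma \ref{l-sup} at the scale $r$. For
$Q=[\tau-r^{2},\tau]\times B_{r}(y)$ this gives
$$
\sup_{Q}\bar u^{p}\leq\Xi J_{n},\qquad
E\,\Xi^{\varepsilon/2}\leq N^{n}\prod_{n\leq k<n'}
(1+p\hat\gamma_{k})^{-\varepsilon q/8},
$$
with $N=N(d,\delta)$. By Chebyshev's inequality and the Borel--Cantelli
lemma, almost surely, for all large $m$ and all triples,
\begin{equation}\label{block}
\sup_{Q}\bar u^{p}\leq N^{n}J_{n}\prod_{n\leq k<n'}
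(1+p\hat\gamma_{k})^{-q/4},
\end{equation}
with a larger $N=N(d,\delta)$. In the same way, Lemma \ref{l-free} with
$l=2d+10$ shows that almost surely, for all large $m$ and all $\tau$,
\begin{equation}\label{err}
|u_{t}|\leq\bar u_{t}+2^{-n/2},\qquad t\in[t_{n},\tau].
\end{equation}
From now on $\omega$ is fixed, and ``large $m$'' means
$m\geq m_{0}(\omega)$, with $m_{0}$ independent of $x_{0}$.

\emph{Step 2: a recursion.} Let $x_{0}\in\partial D$ and choose $y$
with $|y-x_{0}|\leq r/2$. Then $\hat\gamma_{k}\geq\gamma_{k}(x_{0})$
for $k<n'$. The product of $1+p\gamma_{k}$ over the remaining $3(m+1)$
indices of $I_{m}$ is at most $2^{n}$.

Next, $t_{n}\in[T_{m},T]$, and $|x-y|\geq R_{m}/4$ outside
$B_{R_{m}/2}(x_{0})$. Hence
$$
J_{n}^{2}\leq NS_{m}^{2p}
+2^{nd}|D|\,e^{-\kappa n^{6}/16}\sup_{t\leq T}\|u_{t}\|_{\infty}^{2p}.
$$
Since $p\leq n^{2}$, we get $J_{n}\leq N(S_{m}+2^{-n})^{p}$ for large
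$m$. As $\tau$ varies, the cylinders $Q$ cover
$[T_{m+1},T]\times B_{r/2}(x_{0})$. Thus \eqref{block} and \eqref{err}
imply, with $N_{0}=N_{0}(d,\delta)\geq1$,
\begin{equation}\label{rec}
S_{m+1}\leq\Big(N_{0}^{n}\prod_{k\in I_{m}}(1+p\gamma_{k})^{-q/4}
\Big)^{1/p}(S_{m}+2^{-n})+2^{-n/2}
\end{equation}
for every $p=2,\dots,n^{2}$.

\emph{Step 3: the choice of $p$.} Let
$$
A=\max\big((e^{2}N_{0})^{4/q},\ 1+8\capa\bar B_{1}\big)
$$
and $\Gamma_{m}=\Gamma_{m}(x_{0},A)$. By \eqref{means},
$\Gamma_{m}\leq1/8$. If $\Gamma_{m}\geq n^{-2}$, take
$p=\lceil1/\Gamma_{m}\rceil$. Then
$\prod_{I_{m}}(1+p\gamma_{k})\geq A^{n}$, so the first factor in
\eqref{rec} is at most $e^{-2n/p}\leq e^{-n\Gamma_{m}}$. If
$\Gamma_{m}<n^{-2}$, take $p=n^{2}$; the factor is then at most
$N_{0}^{1/n}$. In either case
$$
S_{m+1}\leq e^{-n\Gamma_{m}+N/n}S_{m}+2\cdot2^{-n/2}.
$$
For $W_{m}=\sum_{j<m}2^{j}\Gamma_{j}$ we have $W_{m+1}\leq n/4$, and so
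$$
e^{W_{m+1}}S_{m+1}\leq e^{N/n}e^{W_{m}}S_{m}+2e^{n/4}2^{-n/2}.
$$
Both $1/n$ and $e^{n/4}2^{-n/2}$ are summable in $m$. Since $u$ is
bounded, $e^{W_{m}}S_{m}(x_{0})$ is bounded uniformly in
$m\geq m_{0}$ and $x_{0}$. The finitely many smaller $m$ only affect
the value of $\xi$. \qed

\section{Exceptional times and the proof of Theorem \ref{t3}}\label{s5}

In this section $u$ solves \eqref{model}, $w=(w^{1},\dots,w^{d})$, and
$x_{0}=0$. Let $b$ be a $d$-dimensional Wiener process on another
space, with probability $P'$ and expectation $E'$. Put
$$
\tau(t,x)=t\wedge\inf\{s\in[0,t]:x+b_{s}+\beta(w_{t}-w_{t-s})\notin D\},
\qquad\hat u(t,x)=E'\tau(t,x).
$$
Since $D$ is open, $\hat u$ is lower semicontinuous. Representations of
the following kind are known (cf.\ \cite{Kr03b}, \cite{GG}). We include
a proof because $D$ is arbitrary.

\begin{lemma}\label{l-rep}
Almost surely $u_{t}\geq\hat u(t,\cdot)$ for all $t>0$.
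\end{lemma}

\begin{proof}
For a nonrandom step function $h$ with values in $\bR^{d}$ let $\cE$ be
the exponential martingale of $\int h\,dw$. Then $E(u_{t}\cE_{t})$
solves
$$
\partial_{t}y=\tfrac12(1+\beta^{2})\Delta y+\beta h^{i}(t)D_{i}y+1
$$
in $\WO(D)$ with zero initial value. The Feynman--Kac formula for this
problem extends from smooth sets to $D$ by exhaustion. Together with
the Cameron--Martin theorem, it identifies $y$ with
$E(\hat u(t,\cdot)\cE_{t})$. The variables $\cE_{t}$ are total among
square integrable functionals of $w|_{[0,t]}$. Hence
$u_{t}=\hat u(t,\cdot)$ almost surely for each rational $t$. For other
$t$ use the continuity of $u$ in $L_{2}$ and the lower semicontinuity
of $\hat u$.
\end{proof}

Let $t_{k}$ be strictly decreasing with $0<t_{k}\leq N4^{-k}$, and put
$$
\tau_{k}=t_{k}-t_{k+1},\qquad
y^{t,k}_{s}=w_{t-t_{k+1}}-w_{t-t_{k+1}-s},\quad s\in[0,\tau_{k}].
$$
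The next lemma is a second moment argument of the kind used for fast
and slow points of Brownian motion (see \cite{OT} for the former).

\begin{lemma}\label{l-exc}
For $k\geq k_{0}$ let $F_{k}\subset C([0,\tau_{k}],\bR^{d})$ be closed
sets of Wiener measure $p_{k}$. Suppose that
$\prod_{k_{0}\leq k<l}p_{k}\geq c2^{-l}$ for all $l$. Then almost
surely there is a dense set of $t>0$ such that $y^{t,k}\in F_{k}$ for
all large $k$.
\end{lemma}

\begin{proof}
Take a compact interval $J\subset(0,\infty)$ and a large $k_{1}$. Let
$J_{n}$ be the compact set of $t\in J$ such that $y^{t,k}\in F_{k}$ for
$k_{1}\leq k<n$. Then $P(t\in J_{n})=\pi:=\prod_{k_{1}\leq k<n}p_{k}$.

For $t<t'$ let $l$ be the least $k\geq k_{1}$ with $t_{k}\leq t'-t$.
The paths $y^{t',k}$, $k\geq l$, are independent of $\cF_{t}$, so
$$
P(t,t'\in J_{n})\leq\pi^{2}\prod_{k_{1}\leq k<l}p_{k}^{-1}.
$$
The last product is $1$ if $t'-t\geq t_{k_{1}}$. Otherwise it is at
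most $N2^{l}\leq N(t'-t)^{-1/2}$, with $N$ independent of $k_{1}$.
Therefore
$$
P(J_{n}\neq\emptyset)\geq\frac{(E|J_{n}|)^{2}}{E|J_{n}|^{2}}
\geq\big(1+Nt_{k_{1}}^{1/2}/|J|\big)^{-1}.
$$
By compactness the same bound holds for $\bigcap_{n}J_{n}$. Let
$k_{1}\to\infty$, and then let $J$ run through the intervals with
rational ends.
\end{proof}

We also need two standard facts on the volume $\Sigma$ of the Wiener
sausage $\bigcup_{s\leq T}(F-b_{s})$ of a compact set $F$:
\begin{equation}\label{saus}
E'\Sigma\leq N(T)\capa F,\qquad E'\Sigma^{2}\leq2(E'\Sigma)^{2}.
\end{equation}
The first follows by integrating the equilibrium potential over
$\bR^{d}$. The second follows by writing $\Sigma^{2}$ as a double
integral, ordering the two hitting times, and using the strong Markov
property.

\begin{proof}[Proof of Theorem \ref{t3}]
We look for times $t$ at which the path $s\mapsto\beta(w_{t}-w_{t-s})$
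crosses the scales of large capacity quickly and close to the curve
$\varphi$. Unnumbered constants may depend on $d,\theta,\beta$.

\emph{Step 1: the time scales.} For $k\in I_{m}$ put
$X_{k}=\ln(1+\gamma_{k}/\Gamma_{m}(0,A))$, with $X_{k}=0$ if
$\Gamma_{m}=0$. Then $\gamma_{k}e^{-X_{k}}\leq\Gamma_{m}$ and
$\sum_{I_{m}}X_{k}\leq2^{m}\ln A$. With
$\gamma_{k}'=\gamma_{k}+2^{-k}$ this yields
\begin{equation}\label{X}
\sum_{k}\gamma'_{k}e^{-X_{k}}<\infty,\qquad
\sum_{k\leq n}X_{k}\leq2c_{0}\beta^{2}n .
\end{equation}
Let $M=2^{14}\theta^{-2}$ and $\eta=10Mc_{0}$, and define
$$
\Lambda_{k}=\eta+M\beta^{-2}\sum_{j\geq1}2^{-|j-k|}X_{j},\qquad
L_{k}=1+\Lambda_{k},\qquad t_{k}=\frac{4^{-k}}{\beta^{2}L_{k}} .
$$
The ratios $\Lambda_{k+1}/\Lambda_{k}$ and $L_{k+1}/L_{k}$ lie in
$[1/2,2]$, so that $t_{k}/8\leq t_{k+1}\leq t_{k}/2$. By \eqref{X},
\begin{equation}\label{budget}
\sum_{k\leq n}\Lambda_{k}\leq\eta n+Mc_{0}(10n+8)\leq2\eta n+N .
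\end{equation}

Consider only $k$ with $2^{-k}\leq r_{0}$. Let $r(s)$ and $\chi(s)$ be
linear on each $[t_{k+1},t_{k}]$, with $r(t_{k})=2^{-k}$ and
$\chi(t_{k})=1\wedge(2\Lambda_{k})$. Put
$\psi(s)=\chi(s)\varphi(r(s))$. On $[t_{k+1},t_{k}]$ we have
$|\psi|\leq2^{-k}$ and
$|\psi'|\leq8(1\wedge\Lambda_{k})2^{-k}/\tau_{k}$. Hence
\begin{equation}\label{cost}
\tau_{k}|\psi'/\beta|^{2}\leq128(1\wedge\Lambda_{k})^{2}L_{k}
\leq256\Lambda_{k}.
\end{equation}
If $\Lambda_{k}\geq1$, then $\chi=1$ and
$\dist(\psi,D^{c})\geq\theta2^{-k-1}$ on this interval.

\emph{Step 2: the sets $F_{k}$.} Let
$\psi^{k}_{s}=\psi(t_{k+1}+s)-\psi(t_{k+1})$, and let $Q_{k}$ be the
Wiener measure on $C([0,\tau_{k}],\bR^{d})$ shifted by
$\psi^{k}/\beta$. The first condition on a path $y$ is
\begin{equation}\label{tube}
\max_{s\leq\tau_{k}}|\beta y_{s}-\psi^{k}_{s}|
\leq\rho_{k}:=\theta2^{-k-4}\Lambda_{k}^{-1/2}.
\end{equation}
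Recall that $P'(\max_{s\leq1}|b_{s}|\leq\rho)\geq e^{-N(d)/\rho^{2}}$
for all $\rho>0$. Thus \eqref{tube} has $Q_{k}$-probability at least
$\exp(-N_{1}\Lambda_{k}/L_{k})\geq e^{-N_{1}}$, where
$N_{1}=N_{1}(d,\theta)$.

For $i\geq1$ choose a bounded open set
$O_{i}\supset\bar B_{2^{-i}}\setminus D$ with
$\capa(2^{i}\bar O_{i})\leq\gamma_{i}'$. For $i\leq k$ define
$$
\Sigma_{ki}(y)=E'\Big[\Big|\bigcup_{s\leq\tau_{k}}
(O_{i}-b_{s}-\beta y_{s})\Big|\,
\exp\Big(\max_{s\leq\tau_{k}}\frac{|b_{s}|^{2}}{16\tau_{k}}\Big)\Big].
$$
This functional is lower semicontinuous by Fatou's lemma. We claim that
\begin{equation}\label{meanS}
\int\Sigma_{ki}\,dQ_{k}\leq NL_{k}2^{-id}\gamma_{i}' .
\end{equation}
Split $[0,\tau_{k}]$ into $\lceil L_{k}\rceil$ equal parts. The volume
swept during one part depends only on the increments in that part. By
\eqref{cost}, the Cameron--Martin density of these increments of $y$
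has fourth moment at most $N$. So does the exponential factor in
$\Sigma_{ki}$. Without the shift, the second moment of the volume is at
most $N(2^{-id}\gamma_{i}')^{2}$, by \eqref{saus}, scaling, and the
bound $4^{i}\tau_{k}\leq\beta^{-2}$. H\"older's inequality and
summation over the parts give \eqref{meanS}.

Let $F_{k}$ be the closed set of paths that satisfy \eqref{tube} and
\begin{equation}\label{Scond}
\Sigma_{ki}(y)\leq N_{2}2^{k-i}L_{k}2^{-id}\gamma_{i}',
\qquad1\leq i\leq k .
\end{equation}
By \eqref{meanS} we can fix $N_{2}$, independent of $k$, so that
\eqref{Scond} fails with $Q_{k}$-probability at most
$e^{-N_{1}}(1-e^{-\eta})$. As $\Lambda_{k}\geq\eta$, it follows that
$Q_{k}(F_{k})\geq\exp(-(N_{1}+1)\Lambda_{k})$. By the Cauchy--Schwarz
inequality and \eqref{cost}, the Wiener measure of $F_{k}$ satisfies
$$
p_{k}\geq Q_{k}(F_{k})^{2}e^{-256\Lambda_{k}}\geq e^{-N_{3}\Lambda_{k}},
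\qquad N_{3}=2N_{1}+258 .
$$
We now fix $c_{0}=c_{0}(d,\theta)$ by requiring $2\eta N_{3}=\ln2$. By
\eqref{budget}, Lemma \ref{l-exc} applies.

\emph{Step 3: hitting probabilities.} Fix $\omega$ and a time $t$
provided by Lemma \ref{l-exc}. Put $Y_{s}=\beta(w_{t}-w_{t-s})$ and
$Z_{s}=b_{s}+Y_{s}$. Since $\rho_{k+1}\leq2^{-1/2}\rho_{k}$, summing
\eqref{tube} gives, for large $k$,
\begin{equation}\label{close}
|Y_{s}-\psi(s)|\leq4\rho_{k}=\theta2^{-k-2}\Lambda_{k}^{-1/2},
\qquad s\in[t_{k+1},t_{k}].
\end{equation}
Divide $\bar B_{1/2}\setminus D$ into $k$ pieces. For $i<k$ the $i$th
piece is the part in $\{2^{-i-1}<|x|\leq2^{-i}\}$, and the $k$th piece
is the part in $\bar B_{2^{-k}}$. Let $H_{ki}$ be the event that
$Z_{s}$ lies in the $i$th piece for some $s\in[t_{k+1},t_{k}]$. At such
a time
\begin{equation}\label{far}
|b_{s}|^{2}\geq2^{-8}\theta^{2}4^{-i}-Nt_{k}.
\end{equation}
Indeed, suppose first that $\Lambda_{k}\geq1$. Then \eqref{close} gives
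$\dist(Y_{s},D^{c})\geq\theta2^{-k-2}$ and $|Y_{s}|\leq2^{1-k}$. The
first bound settles the case $i\geq k-2$, and the second the case
$i\leq k-3$. If $\Lambda_{k}<1$, then $4^{-k}\leq Nt_{k}$, and
$|Y_{s}|\leq N2^{-k}$ because $\Lambda_{k}\geq\eta$. This again implies
\eqref{far}.

Let $b^{*}$ be the maximum of $|b_{s}-b_{t_{k+1}}|$ over
$[t_{k+1},t_{k}]$, and let $\ell=4^{k-i}L_{k}$, so that
$4^{-i}/t_{k}=\beta^{2}\ell$. By \eqref{far}, on $H_{ki}$
$$
1\leq Ne^{-2\beta^{2}\ell/M}
\exp\frac{|b_{t_{k+1}}|^{2}+(b^{*})^{2}}{16t_{k}} .
$$
Also on $H_{ki}$, the point $Z_{t_{k+1}}$ belongs to the sausage formed
by $O_{i}$ and the subsequent increments of $Z$. The variable
$b_{t_{k+1}}$ is independent of these increments, and its density
multiplied by $\exp(|x|^{2}/(16t_{k}))$ is at most $Nt_{k}^{-d/2}$.
Integrating over it first and using \eqref{Scond}, we obtain
$$
P'(H_{ki})\leq Ne^{-2\beta^{2}\ell/M}t_{k}^{-d/2}\Sigma_{ki}(y^{t,k})
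\leq N\ell^{d/2+1}e^{-2\beta^{2}\ell/M}\gamma_{i}'
\leq N\ell^{-1}e^{-\beta^{2}\ell/M}\gamma_{i}' .
$$
Here $\ell\geq2^{k-i}L_{i}$ and $\beta^{2}L_{i}/M\geq X_{i}$. Hence
$P'(H_{ki})\leq N2^{i-k}\gamma_{i}'e^{-X_{i}}$, and by \eqref{X} these
probabilities have a finite sum over $i$ and $k$.

\emph{Step 4: conclusion.} Since $Z$ is continuous and $Z_{0}=0$, Step
3 provides an $s_{0}\in(0,t)$ such that
$$
P'(Z_{s}\in D\ \text{for all}\ s\in(0,s_{0}])\geq1/2 .
$$
By the Markov property of $b$, $E'\hat u(t-s,Z_{s})\geq(s_{0}-s)/2$ for
$0<s<s_{0}$. The function $\hat u$ is bounded by $t$, and $Z_{s}\to0$
as $s\downarrow0$. So the upper limit of $\hat u$ at $(t,0)$ is at
least $s_{0}/2$. By Lemma \ref{l-rep} and the lower semicontinuity of
$\hat u$, the solution $u$ does not vanish at $(t,0)$.
\end{proof}

\end{document}
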